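\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Hy}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\la}{\lambda}

\begin{document}

\title[Local connectivity of slices]{Local connectivity of one-dimensional slices\\ of the connectedness locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The connectedness locus of polynomials of degree $d\ge 3$ is often studied
through one-dimensional slices, such as the symmetric cubic family and
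Milnor's curves. We consider all algebraic curves of polynomials, in any
degree, on which the critical points that are not preperiodic form one grand
orbit. We prove that the connectedness locus of such a curve is locally
connected at every parameter that is not infinitely renormalizable. If the
curve has one simple active critical point, then local connectivity of the
whole locus is equivalent to the MLC conjecture. In particular, the
lamination model of the symmetric cubic locus is homeomorphic to it if and only
if MLC holds. We also show that the full cubic locus is locally connected at
every polynomial with an attracting cycle, provided that the polynomial is
not infinitely renormalizable or that MLC holds.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Pol_d$ be the space of monic centered complex polynomials of degree
$d\ge2$ with marked critical points $c_1,\dots,c_{d-1}$. We write $J_f$ and
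$K_f$ for the Julia set and the filled Julia set of $f$, and $\D$ for the unit
disk. Periodic points count as preperiodic. A space is \emph{locally connected
at a point} if the point has arbitrarily small connected neighborhoods. A
polynomial is \emph{infinitely renormalizable} if it has polynomial-like
restrictions whose Julia sets are connected and have arbitrarily large periods.

The connectedness locus $\M_d\subset\Pol_d$ consists of all $f$ with connected
$J_f$. Thurston's lamination \cite{thu} gives a model of the Mandelbrot set
$\M_2$. The model is exact if and only if $\M_2$ is locally connected, which is
the open MLC conjecture. Yoccoz proved local connectivity at all parameters
that are not infinitely renormalizable \cite{hub}. By contrast, $\M_3$ is not
locally connected \cite{lav}, so exact models of this kind can be hoped for
only in parts of it.

Two examples have received particular attention. Milnor's curve $\mathcal S_p$
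consists of the cubic polynomials with a marked critical point of period $p$
\cite{mil09,bm}. The symmetric cubic polynomials $z^3+\la^2z$ have a
connectedness locus $\M_{3,s}$, for which Blokh, Oversteegen, Selinger,
Timorin and Vejandla constructed a lamination $C_sCL$ \cite{bostv1}, an
algorithm that draws it \cite{bostv2}, and a monotone map
$\pi:\partial\M_{3,s}\to\mathbb S/C_sCL$ \cite{bostv3}. They showed that
$\pi$ is a homeomorphism if $\M_{3,s}$ is locally connected. We address local
connectivity for these families and for all families like them.

\begin{definition}\label{d:slice}
Let $X$ be the normalization of an irreducible algebraic curve in $\Pol_d$,
and let $f_t$ be the polynomial with parameter $t\in X$. A marked critical
point is \emph{passive} if it is preperiodic for all $t$, and \emph{active}
otherwise. We call $X$ a \emph{slice} if any two active critical points
satisfy a relation $f_t^a(c_i(t))=f_t^b(c_j(t))$ on $X$. A slice is
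\emph{simple} if exactly one marked critical point is active.
\end{definition}

Put $M_X=\{t\in X: f_t\in\M_d\}$. A component of the interior of $M_X$ is
\emph{attracting} if in it the active critical points are attracted to an
attracting cycle, and \emph{queer} otherwise. The Fatou conjecture for $X$
says that there are no queer components. The unicritical family $z^D+\xi$ is a
slice. We denote its connectedness locus by $\M^u_D$, so that $\M_2^u=\M_2$.

\begin{main}\label{t:A}
For every slice $X$, the continuum $M_X$ is locally connected at each
parameter that is not infinitely renormalizable, at each parameter with a
neutral cycle, and on the boundary of each attracting component. There is a
monotone map of $M_X$ onto a locally connected continuum such that all
non-degenerate point preimages consist of infinitely renormalizable parameters.
\end{main}

\begin{main}\label{t:B}
Let $X$ be a slice of degree $d$ polynomials.
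\begin{enumerate}
\item If $\M^u_D$ is locally connected for $2\le D\le 2^{d-1}$, then so is $M_X$.
\item If $\M^u_D$ has no queer components for $2\le D\le 2^{d-1}$, then
neither has $M_X$.
\item If $X$ is simple, then $M_X$ is locally connected if and only if $\M_2$
is, and $M_X$ has a queer component if and only if $\M_2$ has one.
\end{enumerate}
\end{main}

Thus MLC is equivalent to local connectivity of any one of the curves' loci
$M_{\mathcal S_p}$, and to the statement that $\pi$ is a homeomorphism.
Moreover, our results cover every algebraic curve of cubic polynomials that
contains infinitely many postcritically finite ones (Corollary \ref{c:cubic}).
They also give information about $\M_d$ itself.

\begin{main}\label{t:C}
Let $f\in\M_d$ have $d-2$ finite attracting cycles. If $f$ is not infinitely
renormalizable, or if MLC holds, then $\M_d$ is locally connected at $f$. For
$d=3$, this applies to all polynomials with an attracting cycle.
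\end{main}

Earlier results on local connectivity of slices treat particular families by
means of parameter puzzles. Faught \cite{fau} and Roesch \cite{roe} studied
$\mathcal S_1$; Roesch proved, for polynomials with a fixed critical point of
multiplicity $d-2$, local connectivity outside the copies of $\M_2$ and on the
boundaries of hyperbolic components. Wang \cite{wan} showed that the bounded
hyperbolic components of $\mathcal S_p$ are Jordan disks. The unicritical case
of Yoccoz's theorem is due to Avila, Kahn, Lyubich and Shen \cite{akls}. Zhang
\cite{zha} treats cubic families with a persistent parabolic point, which are
not slices in our sense.

We work with \emph{fibers}, a notion adapted from Schleicher \cite{sch}, and
we rely on theorems of Kiwi \cite{kiw} and of Kozlovski and van Strien
\cite{ks} about the dynamical plane. No parameter puzzle is constructed.
Instead we use two observations. First, the relation ``$s$ lies in the fiber of
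$t$'' is symmetric. So a non-degenerate fiber can be studied from one of its
generic points, and the countably many parabolic and preperiodic parameters
need no local analysis. Second, the critical orbit of an infinitely
renormalizable map is aperiodic in a way that survives passage to a limit
(Lemma \ref{l:aper}). This excludes those parameters from non-degenerate fibers.

We do not prove MLC. By Theorem \ref{t:B}(3), it cannot be avoided if one
wants local connectivity of a simple slice at all points.

\section{Rays and renormalization: classical results}

\subsection{Graphs of rays}

See \cite{mil06} for the basic theory. Call $f\in\M_d$ \emph{admissible} if
every critical point attracted to a finite attracting cycle is preperiodic.
Then these cycles are superattracting, and the components of their basins have
Riemann maps in which $f$ acts by power maps. The images of radii are
\emph{internal rays}. A \emph{ray} is an external or internal ray.

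A periodic ray lands at a repelling or parabolic point. Every such point is
the landing point of a periodic external ray, and all periodic rays landing at
it have the same period. A periodic ray that lands at a repelling point moves
continuously, together with its landing point, under small perturbations of
the polynomial \cite[Appendix B]{gm}. For internal rays one has to assume that
the superattracting cycle persists with the same local degree; the proof is
the same. We refer to this as \emph{stability of rays}.

\begin{definition}\label{d:graph}
Let $f$ be admissible, and let $f^{n!}$ have no multiple fixed points. Denote
by $G_n$ the closure, in the sphere, of the union of all rays fixed by
$f^{n!}$. Put $\Gamma_{n,k}=f^{-k}(G_n)$ and $\Gamma_n=\Gamma_{n,n}$. The
components of the complement of such a graph are its \emph{faces}. For
$x\notin\Gamma_{n,k}$, let $P_{n,k}(x)$ be the face containing $x$.
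\end{definition}

These graphs are finite, connected and forward invariant, and they increase
with $n$ and $k$. Each face is a disk and contains external rays, so it is
determined by their angles. The map $f$ takes each face of $\Gamma_{n,k+1}$
properly onto a face of $\Gamma_{n,k}$.

\begin{theorem}[Kiwi \cite{kiw}]\label{t:kiwi}
Let $f$ be admissible and have no neutral cycles. Then $J_f$ is partitioned
into continua, called \emph{classes}, with the following properties.
\begin{enumerate}
\item The image of a class is a class.
\item Each class meets the impressions of only finitely many external rays,
and is the union of these impressions.
\item The class of a preperiodic point is that point.
\item The class of any other point $x$ is $J_f\cap\bigcap_n\ol{P_{n,n}(x)}$.
\end{enumerate}
\end{theorem}

Kiwi defines the classes through the components of $J_f\sm E$, where $E$ is a
finite set of preperiodic points. These components are the parts of $J_f$ in
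the faces of the graph formed by all rays landing on $E$, which gives (4).
Here one uses that components of attracting basins are Jordan domains
\cite{ry}.

\begin{theorem}[Yoccoz inequality \cite{hub}]\label{t:ply}
Let $z$ be a repelling point of $f\in\M_d$ with period $q$ and multiplier
$\mu$. Suppose that $f^q$ permutes the external rays at $z$ with rotation
number $a/b$, in lowest terms. Then a branch of $\log\mu$ lies in the closed
disk of radius $(q\log d)/b$ that touches the imaginary axis from the right at
$2\pi ia/b$.
\end{theorem}

\subsection{Renormalization}

In \cite{ks}, a polynomial is called \emph{finitely renormalizable} if the
periods of its small Julia sets are bounded. A small Julia set is a periodic
component $L$, containing a critical point, of the set of points that keep
returning to a puzzle piece. We need only the following properties: $L$ is
connected, and if $Q$ is its period, then $f^Q(L)\subset L$ and the sets
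$L,\dots,f^{Q-1}(L)$ lie in puzzle pieces with disjoint interiors.

\begin{theorem}[Theorems 1.1 and 1.2 of \cite{ks}]\label{t:ks}
Let $f\in\M_d$ be finitely renormalizable and have no neutral cycles. Then
$J_f$ is locally connected and carries no invariant line field. Every
polynomial topologically conjugate to $f$ is quasiconformally conjugate to it.
\end{theorem}

\begin{theorem}[Chapter II of \cite{dh}]\label{t:dh}
Let $g_s$ be an analytic family of polynomial-like maps over a disk.
\begin{enumerate}
\item The parameters $s$ for which $g_s$ is hybrid equivalent to a given
polynomial with connected Julia set form an analytic set.
\item If $s_k\to s$, the Julia sets of $g_{s_k}$ are connected, and the
straightenings of $g_{s_k}$ converge, then the limit is quasiconformally
conjugate to the straightening of $g_s$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Theorem 4.1 of \cite{mcm}]\label{t:mcm}
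Let $f_t$ be a holomorphic family over a disk with a simple critical point
$c(t)$. Suppose that, at some parameter but not at all parameters, $c$ lands
on a repelling cycle, and that at this parameter its grand orbit contains no
other critical point. Then there is a topological embedding $\phi$ of $\M_2$
into the disk such that an iterate of $f_{\phi(\xi)}$ has a quadratic-like
restriction about $c$ hybrid equivalent to $z^2+\xi$.
\end{theorem}

\section{Slices and their fibers: preliminaries}

From now on $X$ is a slice and $M=M_X$. We drop $t$ from the notation when it
is clear. Each passive critical point satisfies one relation $f^{a+b}=f^a$ on
all of $X$, because $X$ is irreducible. There is an active critical point,
because $\M_d$ is compact. Fix a holomorphic function $v(t)$ such that, for
each active $c_j$, we have $v=f^{k_j}(c_j)$ with some $k_j\ge1$. Thus $t\in M$
if and only if $v(t)\in K_{f_t}$.

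For $t\notin M$, the point $v(t)$ escapes faster than all critical points.
Hence its B\"ottcher coordinate $\Phi(t)$ is defined. The lifts of radial
half-lines under $\Phi$ are called \emph{parameter rays}. The next lemma is a
standard application of the wringing deformation of Branner and Hubbard.

\begin{lemma}\label{l:escape}
The map $\Phi:X\sm M\to\C\sm\ol\D$ is a finite unbranched covering. The set
$M$ is a continuum, and $\partial M$ is a finite union of continua.
\end{lemma}

\begin{proof}
Let $Y\subset\Pol_d$ be the algebraic set defined by the critical relations
that hold on $X$. Let $G$ be the escape rate of $v$. It is at least $d$ times
the maximal critical escape rate. By the estimates in \cite[\S3]{bh}, both $G$
and $v$ are therefore proper functions on $Y$. The level sets of $v$ are
compact algebraic sets, so they are finite and $Y$ has dimension one.

For $t\notin M$, wringing \cite[\S7]{bh} gives a holomorphic map $w_t$ from the
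half-plane $\{\operatorname{Re}u>0\}$ to $Y$ with $w_t(1)=f_t$ and
$G(w_t(u))=G(t)\operatorname{Re}u$. If $f_t$ is a smooth point of $Y$, then
$w_t$ lifts to $X$. These lifts are locally bounded, so by taking limits we get
such a map into $X$ through every $t\notin M$. Hence $G=\log|\Phi|$ has no
critical points in $X\sm M$, and the proper map $\Phi$ is a covering.

It follows that $X\sm M$ is a finite union of punctured disks, each with
connected boundary. Also, the sets $\{G\le r\}$ with $r>0$ are deformation
retracts of $X$. Their intersection $M$ is therefore connected.
\end{proof}

Let $\Hy$ be the open set of parameters at which $v$ is attracted to a finite
attracting cycle. It is the union of the attracting components. Put
\[
B=M\sm\Hy .
\]
Thus $B$ is the union of $\partial M$ and the queer components. It is compact
and has finitely many components. For $t\in B$ the polynomial $f_t$ is
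admissible.

Let $Z_n$ be the set of parameters at which $f^{n!}$ has a multiple fixed point
or $f^{n+n!}(v)=f^n(v)$. These conditions are algebraic and fail outside $M$,
so $Z_n$ is finite. The countable set $Z=\bigcup Z_n$ consists of the
parameters at which $v$ is preperiodic or $f$ has a parabolic cycle. For
$t\in B\sm Z_n$, the graph $\Gamma_n(t)$ is defined and contains no active
critical point.

\begin{lemma}\label{l:stab}
Let $t\in B\sm Z_n$. For $s\in X$ near $t$, the graph $\Gamma_n(t)$ continues
to a graph $\Gamma_n(s)$ formed by rays of $f_s$ and their endpoints. It moves
by an isotopy that preserves external angles and the dynamics on the graph.
For $s\in B$ it is the graph of Definition \ref{d:graph}.
\end{lemma}

\begin{proof}
The parameter $t$ lies in the closure of an open set disjoint from $\Hy$,
namely $X\sm M$ or a queer component. Consider a finite attracting cycle of
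$f_t$ and its continuation. On this open set, the immediate basin of the cycle
contains only preperiodic critical points. So the cycle is superattracting,
the B\"ottcher map extends to the immediate basin, and all these critical
points lie on the cycle. By the identity theorem, each marked critical point
that lies on the cycle for $t$ does so for all $s$ near $t$, and is periodic
on all of $X$. In particular, local degrees along the cycle are constant. The
same reasoning at other points of $B$ shows that no new attracting cycles
occur there.

Since $t\notin Z_n$, the rays of $G_n$ land at repelling points. By stability
of rays, $G_n$ has the required continuation. We pull it back $n$ times. Only
passive critical points can lie on $\Gamma_n(t)$, and they are vertices. So it
suffices to prove the following claim. Let $z$ be a preperiodic point of $f_t$
whose orbit avoids the active critical points and ends in a repelling or
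superattracting cycle. Then there is a unique continuous germ $z(s)$ with
$z(t)=z$ that satisfies a fixed relation $f_s^{a+b}=f_s^a$, and the local
degree of $f_s$ at $z(s)$ is constant.

For periodic $z$ this follows from the constancy of local degrees along the
cycle. Suppose that the claim holds for $w=f_t(z)$. The critical points of
$f_s$ near $z$ are passive, so by uniqueness their images all equal $w(s)$. A
branched covering between disks with at most one critical value is equivalent
to a power map. Hence $w(s)$ has exactly one preimage near $z$, and the claim
follows by induction.
\end{proof}

\begin{definition}
Parameters $s,t\in B\sm Z_n$ have the \emph{same $n$-type} if there is an
orientation preserving homeomorphism of the sphere that maps $\Gamma_n(t)$
onto $\Gamma_n(s)$, conjugates the dynamics on these graphs, preserves external
angles, and takes the face of each active $c_j(t)$ to the face of $c_j(s)$.
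Parameters $s,t\in B\sm Z$ have the \emph{same type} if this holds for all $n$.
\end{definition}

By Lemma \ref{l:stab}, the $n$-type is locally constant on $B\sm Z_n$. For
parameters of the same type, we identify the faces of $\Gamma_{n,k}$ by their
angles. If $P_{n,k+i}(c_j)$ contains the ray of angle $\theta$, then
$P_{n,k}(f^i(c_j))$ contains the ray of angle $d^i\theta$. Hence the active
critical orbits visit the same faces for both parameters.

\begin{definition}
A \emph{cut neighborhood} of $t\in B$ is a relatively open set $U\subset B$
containing $t$ whose boundary in $B$ is a finite subset of $Z$. The
\emph{fiber} $F(t)$ is the intersection of the closures of all cut
neighborhoods of $t$.
\end{definition}

\begin{lemma}\label{l:fiber}
Let $s,t\in B$.
\begin{enumerate}
\item The fiber $F(t)$ is a continuum.
\item If $s\in F(t)$, then $t\in F(s)$.
\item Every connected subset of $B\sm Z$ containing $t$ lies in $F(t)$.
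\item If $s\in F(t)$ and $s,t\notin Z$, then $s$ and $t$ have the same type.
\item If $F(t)=\{t\}$ or $F(t)\cap Z=\emptyset$, then $F(t)$ has arbitrarily
small connected neighborhoods in $B$ and in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Finite intersections of cut neighborhoods are cut neighborhoods. So every open
set containing $F(t)$ contains the closure of one.

(1) Let $F(t)\subset O_1\cup O_2$, where $O_1\ni t$ and $O_2$ are disjoint open
sets. Choose a cut neighborhood $U$ with $\ol U\subset O_1\cup O_2$. Then
$U\cap O_1$ is a cut neighborhood whose closure lies in $O_1$.

(2) If $U$ is a cut neighborhood of $s$ and $t\notin\ol U$, then $B\sm\ol U$ is
a cut neighborhood of $t$ whose closure misses $s$.

(3) Such a set cannot meet the boundary of a cut neighborhood.

(4) The parameters with the same $n$-type as $t$ form a cut neighborhood of $t$
with boundary in $Z_n$.

(5) Under either assumption, $F(t)$ lies in every cut neighborhood $U$. Each
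component of $\ol U$ either meets $\partial U$ or is a component of $B$. So
there are finitely many components, and the component $C$ containing $F(t)$ is
a neighborhood of $F(t)$ in $B$. Join a point of $\Hy$ close to $F(t)$ to
$F(t)$ by a short geodesic in $X$. It stays in $\Hy$ until it first meets $B$,
and this happens at a point of $C$. Adding these initial segments to $C$ gives
a small connected neighborhood in $M$.
\end{proof}

\section{Yoccoz's theorem for slices}

We first dispose of irrationally neutral cycles. The argument is the one used
for $\M_2$ in \cite{hub}.

\begin{lemma}\label{l:neutral}
If $t\in B$ and $f_t$ has an irrationally neutral cycle, then $F(t)=\{t\}$.
\end{lemma}

\begin{proof}
Let $\mu(s)$ be the multiplier of the continuation of the cycle. It is not
constant, since otherwise there would be neutral cycles outside $M$. Choose a
closed disk $\Delta$ about $t$ in which $\mu(s)=\mu(t)$ only for $s=t$, and in
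which $\mu\ne0$. Then $|\mu|\ge1$ on $B\cap\Delta$. For $s\in B\cap\Delta$, let
$\rho(s)\in\mathbb R/\mathbb Z$ be $\arg\mu(s)/2\pi$ if $|\mu(s)|=1$, and the
rotation number of the external rays at the cycle if $|\mu(s)|>1$.

By stability of rays, $\rho$ is locally constant where $|\mu|>1$. It is also
continuous at points $s$ with $|\mu(s)|=1$. Indeed, let $s_k\to s$ with
$|\mu(s_k)|>1$. Along a subsequence, either $\rho(s_k)$ is constant or its
denominator tends to infinity. In both cases Theorem \ref{t:ply} gives
$\rho(s_k)\to\rho(s)$.

Let $I\ni\rho(t)$ be an open arc with rational endpoints, and put
$U_I=\rho^{-1}(I)$. As $I$ shrinks, the denominators of its rational points
tend to infinity. By Theorem \ref{t:ply}, $\mu(U_I)$ shrinks to $\mu(t)$, so
$U_I$ shrinks to $t$. At a boundary point of a small $U_I$, the function $\rho$
is not locally constant and takes a value in $\partial I$. There $\mu$ is one of
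two roots of unity. Hence $U_I$ is a cut neighborhood of $t$.
\end{proof}

\begin{definition}
A parameter $t\in B\sm Z$ is \emph{regular} if $f_t$ has no neutral cycles.
The \emph{$n$-nest} of a non-preperiodic point $x\in J_f$ is the sequence of
faces $P_{n,k}(x)$, $k\ge0$. A regular parameter is \emph{solenoidal} if there
is an active critical point $c$ with the following property: for each $n$
there is $p\ge1$ such that $c$ and $f^p(c)$ have the same $n$-nest. The least
such $p$ is denoted by $p_n$.
\end{definition}

At a regular parameter, the active critical points lie in $J_f$, and all
passive critical orbits lie on some graph $\Gamma_m$. Being solenoidal depends
only on the type. The $n$-nest of $x$ determines that of $f(x)$. Hence
$f^i(c)$ and $f^j(c)$ have the same $n$-nest if and only if $p_n$ divides
$i-j$, and $p_n$ divides $p_{n+1}$.

\begin{lemma}\label{l:rigid}
If regular parameters $s$ and $t$ have the same type and are not solenoidal,
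then $f_s$ and $f_t$ are affinely conjugate.
\end{lemma}

\begin{proof}
We first show that $f=f_t$ is finitely renormalizable. Suppose not. Take $n$ so
large that the passive critical points lie on $\Gamma_n$, put $N=n!$, and take
a small Julia set $L$ of period $Q>N$. If $L$ met $G_n$, it would contain a
fixed point $w$ of $f^N$. Then the puzzle pieces containing $L$ and $f^N(L)$
would overlap near $w$. This is clear if $w$ is interior to them; otherwise it
holds because $f^N$ fixes every ray landing at $w$. So $Q$ would divide $N$.
Hence $L$ misses $G_n$, and by invariance it misses all the graphs
$\Gamma_{n,k}$. The critical point $c\in L$ is therefore active, and has the
same $n$-nest as $f^Q(c)$. Some $c$ occurs for infinitely many $n$, so $t$ is
solenoidal, a contradiction. The same applies to $f_s$.

By Theorem \ref{t:ks}, both Julia sets are locally connected. So the classes
of Theorem \ref{t:kiwi} are points. Whether two rational external rays land
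together can be read from a graph $\Gamma_n$. Two irrational external rays land
together if and only if they lie in the same face of every $\Gamma_n$. Thus
$f_s$ and $f_t$ have the same landing relation, and the B\"ottcher maps give a
conjugacy between the closures of the basins of infinity.

This conjugacy matches the boundaries of bounded Fatou components, which are
the Jordan curves in the Julia sets. In the Riemann coordinates of the
components it conjugates power maps, so it is a rotation on each boundary
circle. Extend it by these rotations. The diameters of the components tend to
zero, so we obtain a topological conjugacy of the plane. By Theorem
\ref{t:ks}, the two polynomials are quasiconformally conjugate. There are no
invariant line fields on $J_f$, and all critical points in the Fatou set are
preperiodic. Hence the Teichm\"uller space of $f$ is a point \cite{ms}, and the
polynomials are affinely conjugate.
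\end{proof}

We now turn to solenoidal parameters. Although there may be several active
critical points, deep renormalizations turn out to be unicritical.

\begin{lemma}\label{l:renorm}
Let $t$ be solenoidal. Then $p_n\to\infty$, and $c$ can be chosen so that the
following holds. Put $K_n=J_f\cap\bigcap_k\ol{P_{n,k}(c)}$.
\begin{enumerate}
\item For each $m$, the forward orbit of $K_n$ misses $\Gamma_m$ when $n$ is
large.
\item For large $n$, the map $f^{p_n}$ has a polynomial-like restriction
$g:U'\to U$ with filled Julia set $K_n$ and with $c$ as its only critical
point. Its degree $D$ is at most $2^{d-1}$, and $D=2$ if $X$ is simple.
\item For $s\in X$ near $t$, the perturbations $g_s=f_s^{p_n}:U'_s\to U$ are
unicritical too.
\end{enumerate}
In particular, $f_t$ is infinitely renormalizable.
\end{lemma}

\begin{proof}
Suppose that $p_n=p$ for all large $n$. By Theorem \ref{t:kiwi}, the class of
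$c$ is invariant under $f^p$. One of its finitely many angles is then
periodic, so the class contains a periodic point and equals that point. Thus
$c$ is periodic, contrary to $t\notin Z$. Hence $p_n\to\infty$.

(1) Let $K_n^i$ be defined like $K_n$, with $f^i(c)$ in place of $c$. The sets
$\bigcup_iK_n^i$ are forward invariant and decrease with $n$. If they all meet
$\Gamma_m$, then they all contain one point $w$ of the finite set
$G_m\cap J_f$. Take $n\ge m$ and $i$ with $w\in K_n^i$. The rays of
$\Gamma_{n,k}$ landing at $w$ belong to $G_m$, and they divide a neighborhood
of $w$ into finitely many sectors. The germ of one sector lies in
$P_{n,k}(f^i(c))$ for all $k$. This germ is fixed by $f^{m!}$. So $f^i(c)$ and
$f^{i+m!}(c)$ have the same $n$-nest, and $p_n$ divides $m!$. This is
impossible for large $n$.

(2) Consider the active critical points that share their $n$-nest with a point
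of the orbit of $c$. For large $n$ this set $\mathcal C$ does not depend on
$n$. Any of its members can play the role of $c$, with the same periods $p_n$.
Recall that $v=f^{k_j}(c_j)$. Let $c$ be a member of $\mathcal C$ for which
this exponent takes its largest value $k_*$. Take $n$ so large that
$p=p_n>k_*$ and that the sets $K^i_n$ miss the passive critical orbits.

If $c_j\in\mathcal C$ has the nest of $f^i(c)$, where $0\le i<p$, then
$f^{i+k_j}(c)$ has the nest of $v=f^{k_*}(c)$. Hence $i=k_*-k_j$, and
\begin{equation}\label{e:value}
f^{p-i}(c_j)=f^{p-k_*}(v)=f^p(c).
\end{equation}
For large $k$, the faces along the orbit of $P_{n,k+p}(c)$ contain no critical
points other than those of $\mathcal C$, each at its time $i$. By
\eqref{e:value}, the proper map $f^p:P_{n,k+p}(c)\to P_{n,k}(c)$ has one
critical value. So $c$ is its only critical point. Its degree $D$ is the local
degree of $f^p$ at $c$. The orbit of $c$ meets each critical point at most
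once, which gives the stated bounds.

Truncate these two faces by equipotentials in the basin of infinity and in the
attracting basins. We get puzzle pieces whose non-escaping set is $K_n$. Their
boundaries may overlap along rays. For large $k$, the landing points on these
boundaries map to repelling cycles, and $f^p$ is not critical at them. The
usual thickening of puzzle pieces \cite[\S\S1--2]{mil00} now gives a
polynomial-like map with filled Julia set $K_n$.

(3) Shrink $U'$ and $U$ so that the closure of $f^i(U')$ contains no critical
points outside $K_n^i$ for $0\le i<p$. The relations \eqref{e:value} hold on
all of $X$. So $g_s$ also has one critical value.
\end{proof}

The next lemma detects the solenoid with two periodic rays. Such a pair
persists in limits where most of the graphs degenerate.

\begin{lemma}\label{l:aper}
Let $t$ be solenoidal, and let $q\ge1$. There are two periodic external rays,
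of period greater than $q$, that land together and have the following
property. Let $\epsilon_j\in\{0,1\}$ record on which side of these rays the
point $f^j(c)$ lies. Then $\epsilon_j\ne\epsilon_{j+q}$ for infinitely many $j$.
\end{lemma}

\begin{proof}
Choose $n$ so large that Lemma \ref{l:renorm}(2) applies, that $K_n$ misses
$\Gamma_q$, and that $\gcd(q,p_m)=\gcd(q,p_n)$ for all $m\ge n$. The map $g$ is
hybrid equivalent to a unicritical polynomial with only repelling cycles. Such
a polynomial has a fixed point at which $r\ge2$ external rays land. They form
one cycle, and they separate the critical point from the critical value
\cite{gm,sch}.

So $g$ has a fixed point $\alpha$ with $r$ accesses from $\C\sm K_n$, which $g$
permutes cyclically. Some periodic external ray of $f$ lands at $\alpha$, and
its images under the iterates of $f^{p_n}$ occupy all $r$ accesses. Two of
these rays separate $c$ from $f^{p_n}(c)$. Thus $\epsilon_0\ne\epsilon_{p_n}$.
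Their period exceeds $q$ because $\alpha\notin\Gamma_q$.

Take $m\ge n$ such that both rays lie in $G_m$. Then the sequence $\epsilon_j$
has period $p_m$. If $\epsilon_j=\epsilon_{j+q}$ for all large $j$, then it
also has period $\gcd(q,p_m)$. This number divides $p_n$, a contradiction.
\end{proof}

We can now describe the fibers.

\begin{theorem}\label{t:fibers}
A non-degenerate fiber consists of solenoidal parameters of one type. In
particular, it is disjoint from $Z$. The fibers form a partition of $B$.
\end{theorem}

\begin{proof}
By Lemmas \ref{l:neutral} and \ref{l:fiber}(2), a non-degenerate fiber contains
no parameter with an irrationally neutral cycle. So all its points outside $Z$
are regular. Since it is a continuum and $Z$ is countable, these points are
uncountable and dense in it.

Suppose first that $t\notin Z$ and that $F(t)$ is non-degenerate. All points of
$F(t)\sm Z$ have the type of $t$. Only finitely many parameters give
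polynomials affinely conjugate to $f_t$. So, by Lemma \ref{l:rigid}, $t$ is
solenoidal.

We claim that $F(t)\cap Z=\emptyset$. Let $s\in F(t)\cap Z$. Under $f_s$, the
orbit of $c$ lands on a repelling cycle $O$ or converges to a parabolic cycle
$O$. There is no parabolic cycle other than $O$, since it would have to attract
an active critical point. Let $q$ be the period of the external rays landing on
$O$, and take the two angles that Lemma \ref{l:aper} gives for $t$ and $q$.
Their period exceeds $q$. So the rays of $f_s$ with these angles land at
repelling points outside $O$.

Choose $s_i\in F(t)\sm Z$ with $s_i\to s$. For $f_{s_i}$ the two rays land
together, and the sequence of sides is the same sequence $\epsilon_j$ as for
$f_t$. By stability of rays, there are small disks about the points of $O$ that
the closures of the two rays avoid for all large $i$. For each large $j$, the
points $f_s^j(c)$ and $f_s^{j+q}(c)$ lie in one of these disks. The same then
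holds for $f_{s_i}$ with $i$ large. Hence $\epsilon_j=\epsilon_{j+q}$ for all
large $j$, contrary to Lemma \ref{l:aper}. This proves the claim.

Now let $F(t_0)$ be any non-degenerate fiber, and pick $t\in F(t_0)\sm Z$
different from $t_0$. Then $t_0\in F(t)$ by symmetry, so $F(t)$ is
non-degenerate. By the claim, $t_0\notin Z$. Hence the first case applies to
$t_0$ itself.

Finally, let $s$ belong to a non-degenerate fiber $F(t)$. Lemma
\ref{l:fiber}(3) gives $F(t)\subset F(s)$, and then $F(s)\subset F(t)$ in the
same way. So any two fibers coincide or are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
The set $M$ is locally connected at points of $\Hy$, and at points with
degenerate fiber by Lemma \ref{l:fiber}(5). By Theorem \ref{t:fibers}, all
other points are solenoidal. They have no neutral cycles, and they are
infinitely renormalizable by Lemma \ref{l:renorm}.

Suppose that a solenoidal parameter $t$ lies on the boundary of an attracting
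component $H$. Let $q$ be the period of the cycle that attracts $v$ in $H$, and
take the two rays from Lemma \ref{l:aper}. They land together for parameters
near $t$. There are no parabolic cycles in $H$, so by stability the two rays
move continuously and land together throughout $H$. The orbit of $c$ never
meets their closures there, since it stays in the interior of $K_f$. Hence the
sequence of sides is constant on $H$, and by continuity it equals
$(\epsilon_j)$. But in $H$ it is eventually $q$-periodic, a contradiction.

It remains to collapse each fiber to a point. Let $s_k\in F(t_k)$, $s_k\to s$
and $t_k\to t$. A cut neighborhood $U$ of $t$ contains $t_k$ for large $k$, so
$s_k\in\ol U$ and $s\in\ol U$. Hence $s\in F(t)$. Thus the equivalence relation
is closed, and the quotient of $M$ is a metrizable continuum. The quotient map
is monotone by Lemma \ref{l:fiber}(1), and the quotient is locally connected by
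Lemma \ref{l:fiber}(5).
\end{proof}

\section{MLC and the Fatou conjecture for slices}

\subsection{Preliminaries}

If $W$ is a queer component, then $W\sm Z$ is connected and dense in $W$. So
$\ol W$ lies in one fiber. It follows that every non-degenerate fiber contains
uncountably many points of $\partial M$.

\begin{lemma}\label{l:lc}
The set $M$ is locally connected if and only if all fibers are points.
\end{lemma}

\begin{proof}
One direction is Lemma \ref{l:fiber}(5). Suppose that $M$ is locally connected
and that $F$ is a non-degenerate fiber. For $s\in F$, let $A$ be the set of
angles whose external rays lie in $P_{n,n}(v)$ for all $n$. This set depends
only on the type, so it is the same for all $s\in F$. These rays accumulate on
the class of $v$, so $A$ is finite by Theorem \ref{t:kiwi}.

By Carath\'eodory's theorem, applied to the punctured disks that form $X\sm M$,
each $s\in F\cap\partial M$ is the landing point of a parameter ray. Let
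$\theta$ be its angle, and let $s'$ be a point of this ray close to $s$. By
Lemma \ref{l:stab}, the graph $\Gamma_n$ persists at $s'$, and $v(s')$ lies in
the continuation of the face $P_{n,n}(v(s))$. The part of the dynamical ray of
angle $\theta$ from $v(s')$ to infinity cannot cross the graph. So $\theta$ is
one of the angles of this face. As $n$ is arbitrary, $\theta\in A$. By Lemma
\ref{l:escape}, only finitely many parameter rays have angles in $A$. Hence
$F\cap\partial M$ is finite, a contradiction.
\end{proof}

\begin{lemma}\label{l:family}
Let $F$ be a non-degenerate fiber, let $t\in F\cap\partial M$, and let $g_s$ be
a family given by Lemma \ref{l:renorm} at $t$. If $\Delta$ is a small disk about
$t$, then the Julia set of $g_s$ is connected for all $s\in F\cap\Delta$. The
maps $g_s$ with $s$ in an uncountable subset of $F\cap\Delta$ cannot all be
hybrid equivalent.
\end{lemma}

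\begin{proof}
Write $p=p_n$ and $P=P_{n,k}(c)$, where $k$ is so large that
$J_{f_t}\cap\ol P\subset U'$. Let $P(s)$ be the continuation of $P$. As
$s\to t$, the limit points of $J_{f_s}\cap P(s)$ lie in $\ol P$ and outside all
attracting basins of $f_t$, including that of infinity. So they lie in
$J_{f_t}\cap\ol P$. Hence $J_{f_s}\cap P(s)\subset U'_s$ for $s$ near $t$. If
$s\in F$, then $s$ has the type of $t$, so all points $f_s^{jp}(c)$ lie in
$J_{f_s}\cap P(s)$. Thus the critical orbit of $g_s$ does not escape.

Suppose that uncountably many of these maps are hybrid equivalent. By Theorem
\ref{t:dh}(1), so are all $g_s$ with $s\in\Delta$. Then $c(s)$ has a bounded
orbit for all $s\in\Delta$, contrary to $t\in\partial M$.
\end{proof}

\subsection{Reduction to unicritical polynomials}

\begin{proof}[Proof of Theorem \ref{t:B}]
Suppose that $F$ is a non-degenerate fiber, and use the notation of Lemma
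\ref{l:family}. For $s\in F\cap\Delta$, let $z^D+\xi(s)$ be the straightening
of $g_s$. The number $\xi(s)^{D-1}$ is well defined. Since $s$ is regular, this
polynomial has only repelling cycles and an infinite critical orbit.

Assume that $\M^u_D$ has no queer components. Then $\xi(s)\in\partial\M_D^u$.
A polynomial on this boundary is affinely conjugate to every polynomial that is
quasiconformally conjugate to it. Indeed, otherwise scaling the Beltrami
coefficient would give a non-constant holomorphic disk in $\M_D^u$ through it.
Hence, by Theorem \ref{t:dh}(2), the function $\xi^{D-1}$ is continuous on
$F\cap\Delta$.

(1) Let $\M^u_D$ be locally connected. By Lemma \ref{l:lc}, applied to the
slice $z^D+\xi$, its fibers are points. In particular, it has no queer
components. Take a non-degenerate continuum $C\subset F\cap\Delta$. The
parameters $\xi(s)$ with $s\in C$ form finitely many continua. Each of them
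lies in a fiber of $\M^u_D$ by Lemma \ref{l:fiber}(3), and so is a point. This
contradicts Lemma \ref{l:family}. Hence all fibers of $M$ are points, and $M$
is locally connected.

(2) Suppose that $W$ is a queer component of $M$. Let $F$ be the fiber
containing $\ol W$, and choose $t\in\partial W$. The family is stable on $W$.
So on some disk in $W\cap\Delta$ all $f_s$ are quasiconformally conjugate
\cite{ms}, and so are the straightenings of the maps $g_s$. If $\M_D^u$ has no
queer components, then $\xi^{D-1}$ is constant on this disk. This contradicts
Lemma \ref{l:family}.

(3) If $X$ is simple, then $D=2$ in the arguments above. This gives one
direction of each equivalence. For the other, take a point of $\partial M$ at
which the active critical point $c$ is simple. Choose a repelling cycle whose
period exceeds those of the passive orbits. By Montel's theorem, at some nearby
parameter $c$ lands on the continuation of this cycle. Its grand orbit then
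contains no other critical point, and Theorem \ref{t:mcm} gives an embedding
$\phi:\M_2\to M$.

Let $F_2$ be a non-degenerate fiber of $\M_2$. For $\xi\in F_2$, the critical
point of $z^2+\xi$ is neither preperiodic nor attracted to an attracting or
parabolic cycle. The same holds for $c$ at $\phi(\xi)$. So $\phi(F_2)$ is a
non-degenerate continuum in $B\sm Z$, and it lies in a fiber. By Lemma
\ref{l:lc}, if $\M_2$ is not locally connected, then neither is $M$. If $\M_2$
has a queer component, then some $F_2$ has interior. By invariance of domain,
so has $B$, and $M$ has a queer component.
\end{proof}

An irreducible algebraic curve in $\Pol_d$ is \emph{special} if it contains
infinitely many postcritically finite polynomials \cite{bd}. By
\cite{fg,gy}, on a special curve of cubic polynomials one of the following
holds identically: a critical point is preperiodic, the two critical orbits
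merge, or the polynomials are symmetric.

\begin{corollary}\label{c:cubic}
The following statements hold.
\begin{enumerate}
\item The connectedness locus of every special curve of cubic polynomials is
locally connected at each parameter that is not infinitely renormalizable. It
is locally connected if $\M_2$, $\M_3^u$ and $\M_4^u$ are.
\item For each $p$, the connectedness locus of $\mathcal S_p$ is locally
connected if and only if MLC holds.
\item The set $\M_{3,s}$ is locally connected if and only if MLC holds. So the
map $\pi:\partial\M_{3,s}\to\mathbb S/C_sCL$ is a homeomorphism if and only if
MLC holds.
\end{enumerate}
\end{corollary}

\begin{proof}
Curves of the first two kinds are slices after normalization, and the
components of $\mathcal S_p$ are simple slices. A finite union of closed sets
is locally connected at a point if each set containing the point is. So local
connectivity passes from the normalization to the curve.

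The map $w=z^2$ semiconjugates $z^3+\la^2z$ to $w(w+\la^2)^2$. The latter
polynomial has a critical point $-\la^2$ that maps to the fixed point $0$.
After a translation, these polynomials form a simple slice $X$ with parameter
$\la^2$. The set $\M_{3,s}$ is the preimage of $M_X$ under $\la\mapsto\la^2$,
and $0$ is an interior point of both sets. So they have the same local
topology. At a solenoidal parameter of $X$, the orbits of the sets $K_n$ miss
$0$ for large $n$. The polynomial-like restrictions then lift under $w=z^2$,
and $z^3+\la^2z$ is infinitely renormalizable. Now apply Theorems
\ref{t:fibers} and \ref{t:B}.

If $\M_{3,s}$ is locally connected, then $\pi$ is a homeomorphism by
\cite{bostv3}. Conversely, if $\pi$ is a homeomorphism, then $\partial\M_{3,s}$
is a continuous image of the circle. Hence $\M_{3,s}$ is locally connected.
\end{proof}

\section{Local connectivity of the full locus}

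\subsection{Changing the multipliers}

Fix periods $q_2,\dots,q_{d-1}$. Let $\B$ be the set of $f\in\M_d$ with the
following properties. For $j\ge2$, the point $c_j$ lies in the immediate basin
of an attracting cycle of period $q_j$. These cycles are distinct, and $c_1$ is
not attracted to any attracting cycle. Let $\Lambda(f)\in\D^{d-2}$ be the
vector of multipliers of these cycles, and put $\B_0=\B\cap\Lambda^{-1}(0)$.

For $f\in\B$, the first return map to each component of these immediate basins
has degree two. So the multiplier surgery of Douady, Hubbard and Sullivan
applies \cite[Chapter 4]{bf}. For each $\la\in\D^{d-2}$ it gives a unique
$f^{(\la)}\in\B$ with $\Lambda(f^{(\la)})=\la$ that is related to $f$ by a
quasiconformal homeomorphism $h$ as follows. The map $h$ is tangent to the
identity at infinity, is a conjugacy outside a compact subset of the immediate
basins, and satisfies $\bar\partial h=0$ almost everywhere outside the full
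basins of these cycles. By uniqueness, $(f^{(\la)})^{(\la')}=f^{(\la')}$.

The polynomial $f^{(\la)}$ is continuous in $\la$. Where all $\la_j\ne0$, it is
given by Beltrami coefficients on the quotient tori of the cycles, which can be
taken holomorphic in the numbers $\log\la_j$. Hence it is holomorphic on all of
$\D^{d-2}$. Motions of this kind were used for quadratic rational maps by
Bassanelli and Berteloot \cite{bb}.

\begin{lemma}\label{l:product}
The map $f\mapsto(f^{(0)},\Lambda(f))$ is a homeomorphism of $\B$ onto
$\B_0\times\D^{d-2}$.
\end{lemma}

\begin{proof}
The map is a bijection with inverse $(f,\la)\mapsto f^{(\la)}$. So it suffices
to show that $f^{(\la)}$ is jointly continuous on $\B\times\D^{d-2}$. Let
$\Sigma$ be the set of tuples $(f,z_2,\dots,z_{d-1})$ in which $f\in\Pol_d$ and
$z_j$ is an attracting fixed point of $f^{q_j}$. It is a complex manifold of
dimension $d-1$, and the multipliers define a holomorphic map
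$\Sigma\to\D^{d-2}$. For $f\in\B$, take $z_j$ in the Fatou component of $c_j$.
Then $\sigma_f:\la\mapsto f^{(\la)}$ is a holomorphic section of this map. Its
image is a smooth hypersurface. Any two such hypersurfaces coincide or are
disjoint.

Let $f_k\to f$ in $\B$. The sections $\sigma_{f_k}$ are uniformly bounded,
because $\M_d$ is compact. Any limit $\sigma$ of them is a holomorphic section
through $f$. Let $\psi$ be a local defining function for the image of
$\sigma_f$ near $f$. Near $\Lambda(f)$, each function $\psi\circ\sigma_{f_k}$
either has no zeros or vanishes identically. Their limit $\psi\circ\sigma$
vanishes at $\Lambda(f)$. By Hurwitz's theorem it vanishes identically, so
$\sigma=\sigma_f$. Hence $\sigma_{f_k}\to\sigma_f$ locally uniformly.
\end{proof}

\subsection{Passing from slices to $\M_d$}

\begin{proof}[Proof of Theorem \ref{t:C}]
If all critical points of $f$ are attracted to attracting cycles, then $f$ is an
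interior point of $\M_d$. Otherwise, after relabeling the critical points, $f$
belongs to a set $\B$ as above.

At $f^{(0)}$, the points $c_2,\dots,c_{d-1}$ are periodic. The equations
$f^{q_j}(c_j)=c_j$ define an algebraic set whose components have dimension at
least one. They have dimension exactly one by the properness argument in Lemma
\ref{l:escape}, so their normalizations are simple slices. Near $f^{(0)}$, the
set $\B_0$ is the union of the images of the sets $B$ in the finitely many
branches through $f^{(0)}$.

In each branch, the fiber of the parameter of $f^{(0)}$ is a point. If MLC
holds, this follows from Theorem \ref{t:B}(3) and Lemma \ref{l:lc}. If $f$ is
not infinitely renormalizable, then this parameter is not solenoidal. Indeed,
$f$ and $f^{(0)}$ are conjugate near their Julia sets, and the sets $K_n$ of
Lemma \ref{l:renorm} lie in the Julia set. So Theorem \ref{t:fibers} applies.

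By Lemma \ref{l:fiber}(5), $\B_0$ is locally connected at $f^{(0)}$. By Lemma
\ref{l:product}, $\B$ is locally connected at $f$. Near $f$, the set $\B$ is
closed, and $\M_d\sm\B$ consists of hyperbolic polynomials and is open in
$\Pol_d$. So the straight segment from a nearby point of $\M_d$ to $f$ stays in
$\M_d$ until it first meets $\B$. Adding these initial segments to a small
connected neighborhood of $f$ in $\B$ gives a small connected neighborhood of
$f$ in $\M_d$.
\end{proof}

\end{document}
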